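\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Nul}{\mathcal{N}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Cone}{\mathsf{C}}
\newcommand{\Vp}{\overline{V}_{\!+}}
\newcommand{\QME}{\mathsf{QME}}
\newcommand{\Bd}{\mathsf{B}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

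\title[Wightman axioms for perturbative Yang--Mills theory]{The Wightman axioms for perturbative Yang--Mills theory from a receding smoothened boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the gauge-invariant fields of four-dimensional Yang--Mills theory, with compact semisimple gauge group, satisfy the Wightman axioms to all orders of renormalised perturbation theory. The new statements are positivity, in the sense of formal power series and for all Schwartz test functions, and the cluster property. We switch the interaction on across a smoothened Cauchy surface, where, following Rejzner and Schiavina, the quantum master equation fails by a boundary current. We then let the surface recede to past infinity. The current defines the interacting BRST differential, while its contribution to expectation values decays, so that the limiting vacuum is BRST invariant. The indefinite state space of this vacuum turns out to be a flat deformation of a space of smooth Fock wave functions, on which the Kugo--Ojima mechanism can be made to work. Along the way we obtain a short proof of the existence of the weak adiabatic limit, with a rate of convergence.
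\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A relativistic quantum field theory is expected to come with a vacuum: a Poincar\'e-invariant state of positive energy, whose correlation functions determine a Hilbert space and the fields acting on it. The Wightman axioms \cite{SW} make this expectation precise. For Yang--Mills theory in four dimensions their verification is part of a famous open problem \cite{JW}, and one might suppose that its perturbative version, at least, was settled long ago.

To our knowledge it was not. Covariant perturbation theory starts from an indefinite scalar product, and the removal of unphysical states rests on BRST symmetry \cite{KO}. Massless fields require an infrared cutoff, and the cutoff breaks this symmetry. Three rigorous approaches come close to the goal.
\begin{enumerate}
\item Perturbative algebraic quantum field theory (pAQFT) constructs the local algebras of observables \cite{DF,Hol08,FR}. Positive representations were obtained by D\"utsch and Fredenhagen for electrodynamics and by Hollands for Yang--Mills theory. Both use a compact space, and their states are not Poincar\'e invariant.
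\item The weak adiabatic limit of Epstein and Glaser \cite{EG}, extended to massless fields in \cite{BS}, removes the cutoff in vacuum expectation values. Duch \cite{Duc17,Duc18} proved that it exists for Yang--Mills theory. This gives a Poincar\'e-invariant, but indefinite, functional on the gauge-fixed fields.
\item Flow equations give Euclidean correlation functions and their Ward identities to all orders \cite{FHH,EGK}. They have not led to a physical state space.
\end{enumerate}

Two steps separate these results from a state that is both invariant and positive. One has to show that the limit in (2) is BRST invariant. One also has to prove positivity directly in the limit, because positivity of formal power series is not a closed condition (Remark \ref{rmk:notclosed}).

We supply both steps. Our starting point is an idea of Rejzner and Schiavina \cite{RS}. They regard the region where a cutoff $g$ varies as a \emph{smoothened boundary}, and keep the resulting failure of the quantum master equation,
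\[
\QME(V[g])+J[g]=0,\qquad \supp J[g]\subset\supp dg,
\]
as part of the structure of the theory. For a smoothened Cauchy surface, the current $J$ corrects the Batalin--Vilkovisky (BV) operator by a commutator. In \cite{RS} the boundary stays at a finite distance. Here we move it to times of order $-2^N$, thicken it in proportion, and follow the current as $N\to\infty$.

Moving the boundary acts on the free algebra by automorphisms $\beta_N$, and the current defines an interacting BRST differential $s$ on all of that algebra. If $\omega_0$ is the free vacuum, we show (Theorems \ref{thm:limit} and \ref{thm:ward}) that, at each order in the coupling constant $\lambda$,
\[
\omega_0(\beta_NX)=\omega(X)+O(N^k2^{-N}),\qquad \omega_0(\beta_N\,sX)=O(N^k4^{-N}).
\]
Thus the limit $\omega$ exists and is BRST invariant. Our central result (Theorem \ref{thm:positivity}) is that, for $X$ of ghost number zero,
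\[
sX=0\quad\Longrightarrow\quad\omega(X^*\star X)\geq0 .
\]
From this and the estimates above we deduce that \emph{the gauge-invariant fields of Yang--Mills theory satisfy all the Wightman axioms over $\CC[[\lambda]]$}, including uniqueness of the vacuum (Theorem \ref{thm:wightman}).

These are statements about formal power series, for the pure gauge theory in Feynman gauge. We claim nothing about convergence or a mass gap. Ultraviolet renormalisation is taken from \cite{Hol08}, and Theorem \ref{thm:hollands} lists what we use.

\medskip
\noindent\textbf{Proof strategy overview.} We use a cutoff that depends on time only, as Fredenhagen and Lindner did for thermal states \cite{FL}. After a dilation, the step from one boundary to the next is a formal perturbation of the identity that depends polynomially on $N$. The dilation itself contracts every functional without constant term. Seen from the boundary, each observable therefore tends to a multiple of the unit, which commutes with the current. This is Wilson's picture of irrelevant operators, and it is close in spirit to the operator product expansion of \cite{Hol07}.

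For positivity we want to use the deformation argument of \cite{DF}. That argument takes place in power series over a fixed free state space, whereas the state space of $\omega$ is not given in this form. We show that every annihilator of the free vacuum deforms to an annihilator of $\omega$. The deformation is built from operators whose momentum transfer lies outside the forward cone, which generate the left ideal in Doplicher's form of the spectrum condition \cite{Dop}. It then remains to establish the Kugo--Ojima mechanism for wave functions that are smooth at the tip of the light cone, where the usual homotopy is singular.

\section{Preliminaries and Background}

We set $\hbar=1$ and work on $\RR^4$ with signature $(+,-,-,-)$. We write $t=x^0$, $p^2$ for the Minkowski square, $|\cdot|$ for Euclidean norms, and $\jb{p}=(1+|p|^2)^{1/2}$. The causal future and past are denoted by $\Jc^\pm$. The closed forward cone is $\Vp$, its boundary is $\Cone$, and $\mu$ is the invariant measure on $\Cone$. Statements about power series in $\lambda$ are meant coefficient by coefficient, and all constants and indices in an estimate may depend on the order.

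\subsection{Free fields and functionals}

Let $\mathfrak g$ be the Lie algebra of a compact semisimple group. The hermitian $\mathfrak g$-valued fields $\varphi=(A,B,c,\bar c)$ have ghost numbers $(0,0,1,-1)$ and dimensions $(1,2,1,1)$.\footnote{It is also common to give $c$ and $\bar c$ the dimensions $0$ and $2$. The two gradings differ by the ghost number.} The free equations in Feynman gauge and the free BRST differential are
\begin{gather*}
\Box A=\Box c=\Box\bar c=0,\qquad B=-\partial\cdot A,\\
s_0A=dc,\qquad s_0\bar c=iB,\qquad s_0c=s_0B=0.
\end{gather*}
The vacuum two-point function is $\Delta^+(x-y)=\int_\Cone\eta(l)e^{-il(x-y)}d\mu(l)$, with $\eta$ a matrix of polynomials. Its $(A,c,\bar c)$ block is constant and invertible. Its $A$ block is minus the Minkowski metric times a scalar product on $\mathfrak g$.

A polynomial functional $X$ is a finite sequence of graded symmetric kernels $X_n$. We describe these by their values $\hat X_n(p_1,\dots,p_n)$ on plane waves $e^{ip_jx}$, and suppress component indices. Let $D$ denote multiplication by the total momentum $\sum_jp_j$. It generates the translations $\tau_a$.

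\begin{definition}[Quasilocal functionals]
For integers $r,m\geq0$ put
\[
|X|_{r,m}\doteq\sum_n\max_{|\alpha|\leq m}\sup_p\,\jb{p}^{-r}|\partial^\alpha\hat X_n(p)|,
\qquad
\|X\|_{r,m}\doteq\max_{|\alpha|\leq m}|D^\alpha X|_{r,m}.
\]
Let $\W_r$ be the Fr\'echet space of functionals of degree at most $r$ with $\|X\|_{r,m}<\infty$ for all $m$. Let $\W=\bigcup_r\W_r$, and let $\W_c\subset\W$ consist of the functionals with compact spacetime support.

A linear map $L\colon\W\to\W$ is \emph{tame} if for each $r$ there is $r'$ with $L\W_r\subset\W_{r'}$, and for each $m$ there is $m'$ such that, on $\W_r$,
\[
|LX|_{r',m}\lesssim|X|_{r,m'},\qquad\|LX\|_{r',m}\lesssim\|X\|_{r,m'} .
\]
\end{definition}

Cutting off large momenta approximates any $X\in\W_r$, in $\W_{r+1}$, by functionals with Schwartz kernels. We use the same seminorms for unsymmetrised kernels. The next estimate is a variant of Theorem 0 of \cite{EG}.

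\begin{lemma}[Contractions]\label{lem:contraction}
Let $\nu$ be a measure of polynomial growth on $(\RR^4)^k$, with $|l|\lesssim|l_1+\dots+l_k|$ on its support. Put $(u\circ v)(p,q)=\int u(p,-l)v(l,q)\,d\nu(l)$. For each $r$ there are $r',M$ such that, for all $m$,
\begin{gather*}
|u\circ v|_{r',m}\lesssim\|u\|_{r,m+M}|v|_{r,m},\qquad
|u\circ v|_{r',m}\lesssim|u|_{r,m}\|v\|_{r,m+M},\\
\|u\circ v\|_{r',m}\lesssim\|u\|_{r,m+M}\|v\|_{r,m+M}.
\end{gather*}
\end{lemma}
\begin{proof}
On $\supp\nu$ we have $\jb{l}\lesssim\jb{p}\jb{\sum p_j-\sum l_j}$, and $\sum p_j-\sum l_j$ is the total momentum of $u(p,-l)$. Hence, for $|\alpha|\leq m$,
\[
|\partial_p^\alpha u(p,-l)|\lesssim\jb{p}^{r+M}\jb{l}^{r-M}\max_{|\alpha'|\leq M}|D^{\alpha'}u|_{r,m}.
\]
Choose $M$ so that $\jb{l}^{2r-M}$ is integrable, and $r'=2r+M$. This gives the first estimate, and the second is symmetric to it. The third follows from $D(u\circ v)=Du\circ v+u\circ Dv$.
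\end{proof}

The star product $X\star Y=\sum_k\frac1{k!}\langle X^{(k)},(\Delta^+)^{\otimes k}Y^{(k)}\rangle$ is a finite sum of such contractions. It makes $\W$ a graded $*$-algebra, in which multiplication by a fixed element is tame. Graded commutators vanish at spacelike separation. The free vacuum is $\omega_0(X)=X_0$, and $s_0$ is a tame derivation with
\[
\omega_0\circ s_0=0,\qquad(s_0X)^*=(-1)^{|X|}s_0(X^*),
\]
where $|X|$ is the ghost number. Let $\I$ consist of the functionals whose kernels vanish on tensor products of plane-wave solutions of the free equations. It is a closed, $s_0$-stable $*$-ideal, annihilated by $\omega_0$. We write $\approx$ for equality modulo $\I$.

Finally, let $\delta$ be the dilation that halves supports:
\[
(\widehat{\delta X})_n(p)=2^{-d}\hat X_n(p/2),
\]
where $d\geq n$ is the sum of the dimensions of the $n$ fields. It is a $*$-automorphism preserving $\omega_0$ and $\I$, and
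\begin{equation}\label{e:contract}
|\delta X|_{r,m}\leq\tfrac12|X|_{r,m}\qquad\text{if }\omega_0(X)=0 .
\end{equation}

\begin{lemma}\label{lem:ad}
For $K\in\W_c$ of definite parity, the integral over spatial translations
\[
\ad_KX\doteq\int_{\RR^3}[\tau_aK,X]_\star\,da
\]
defines a tame graded derivation of $\W$, which preserves $\I$.
\end{lemma}
\begin{proof}
A dyadic partition of unity on each $\RR^{4n}$ gives $X=\sum_{j\geq0}X^j$, with $X^j$ supported in $|x|\leq2^j$. For $j\geq1$ and any $k$, the $j$th cutoff has the form $4^{-jk}\psi_k(2^{-j}x)|x|^{2k}$ with $\psi_k\in C_c^\infty$. In momentum space $|x|^{2k}$ is a differential operator, and $\psi_k(2^{-j}x)$ is convolution with a function whose absolute moments are bounded uniformly in $j$. Hence $|X^j|_{r,m}\lesssim4^{-jk}|X|_{r,m+2k}$, and likewise for $\|\cdot\|$.

The commutator $[\tau_aK,X^j]_\star$ vanishes unless $|a|\lesssim2^j$, and $\|\tau_aK\|_{r,m}\lesssim\jb{a}^m$. By Lemma \ref{lem:contraction}, with $k$ large, the integral and the sum over $j$ converge absolutely and obey the required estimates. The algebraic properties pass to the limit.
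\end{proof}

\subsection{Positivity of formal power series}

\begin{definition}[\cite{DF}]
For $b\in\CC[[\lambda]]$ we write $b\geq0$ if $b=\bar aa$ for some $a\in\CC[[\lambda]]$. Equivalently, $b$ is real and is either zero or of the form $\lambda^{2k}(b_0+O(\lambda))$ with $b_0>0$.
\end{definition}

\begin{remark}\label{rmk:notclosed}
The series $\epsilon-\lambda^2$ is positive for each $\epsilon>0$, but its limit is not. For the same reason the class of test functions matters. Consider a two-point function with spectral measure $\rho_0-\lambda^2\rho_1$, where $\rho_0,\rho_1\geq0$ are nonzero smooth densities with disjoint supports. It is positive on compactly supported test functions, whose Fourier transforms cannot vanish on an open set. It is not positive on Schwartz functions. We shall prove positivity on Schwartz functions.
\end{remark}

\section{Yang--Mills theory in pAQFT}

This section recalls the renormalised theory with a compactly supported cutoff.

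\subsection{Time-ordered products and M{\o}ller maps}

Adjoin antifields $\varphi^\ddagger$, of dimension $3-\dim\varphi$, as external fields. A \emph{local functional} is the integral of a density that is polynomial in fields, antifields and their derivatives, with compactly supported smooth coefficients. We allow power series in $\lambda$ of these. For a density $O$ with constant coefficients we write $O(f)=\int fO$. The interaction is
\[
V[g]=\int v[g],\qquad v[g]=\lambda gL_1+\lambda^2g^2L_2,\qquad g\in C_c^\infty(\RR^4,\RR),
\]
where $L_1$ and $L_2$ are the cubic and quartic parts of the gauge-fixed BV Lagrangian. Both have dimension $4$. The free BV operator $Q_0$ acts as $s_0$ on fields, and sends antifields to the free equations plus terms linear in antifields.

We use Hollands' construction, restricted to Minkowski spacetime. See \cite{BD} for the origin of (T5), \cite{FR} for the language of functionals, and \cite{RS} for the reading of (T6) as a modified quantum master equation.

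\begin{theorem}[{\cite[Sections 3 and 4]{Hol08}}]\label{thm:hollands}
There are graded symmetric multilinear maps $T_n$ on local functionals, with $T_0=1$ and $T_1=\mathrm{id}$, having the following properties. Put $S(F)=T(e^{iF})$.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $T_n(F_1,\dots,F_n)=T_k(F_1,\dots,F_k)\star T_{n-k}(F_{k+1},\dots,F_n)$ if the supports in the first group do not meet the causal past of those in the second.
\item $T_n(O_1(f_1),\dots,O_n(f_n))$ is a finite sum of terms
\[
\int w(x_1,\dots,x_n)\prod_jf_j(x_j)O'_j(x_j)\,dx,
\]
with $w$ a translation-invariant tempered distribution and $O'_j$ monomials.
\item The $T_n$ are covariant under the proper orthochronous Poincar\'e group and preserve ghost number. For real even $F$, $S(F)$ is unitary.
\item $\delta^NT_n(\delta^{-N}O_1(f_1),\dots,\delta^{-N}O_n(f_n))$ is a polynomial in $N$, whose coefficients have the form in \textup{(T2)}.
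\item $Q_0S(F)=iT(\QME(F)\otimes e^{iF})$, where $\QME(F)$ is $Q_0F+\frac12\{F,F\}$ plus an anomaly term. The Taylor coefficients of $\QME$ are local and covariant, and have the same reality property as $s_0$. The consistency condition $\langle\QME'(F),\QME(F)\rangle=0$ holds.
\item $\QME(V[g])+J[g]=0$, where $J[g]=\int j[g]$. The density $j[g]=O(\lambda)$ is real, has ghost number $1$, and is polynomial in $g$ and its derivatives at each order. Each term contains a derivative of $g$, and has dimension $5$ when these derivatives are counted.
\end{enumerate}
\end{theorem}

Write $S_g=S(V[g])$. The retarded M{\o}ller map is $R_g(F)=S_g^{-1}\star T(F\otimes e^{iV[g]})$, and $R_g(F'\otimes F)$ is defined in the same way.

The expression in (T2) depends continuously on $f_1\otimes\dots\otimes f_n\in\Sch(\RR^{4n})$, with values in a fixed $\W_r$. Indeed $w$ has finite order, derivatives in $p$ multiply the test function by polynomials, and $D$ can be moved onto the test function. In particular $R_g(F)\in\W_c[[\lambda]]$, with support in $\supp F\cup\supp g$.

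The following are standard consequences of (T1) and unitarity \cite{BF,BDF}.

\begin{lemma}\label{lem:causal}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $R_g(F)$ depends only on the values of $g$ near $\Jc^-(\supp F)$, and $R_g(F)^*=R_g(F^*)$.
\item $R_g(F'\otimes F)=R_g(F')\star R_g(F)$ if $\supp F'\cap\Jc^-(\supp F)=\emptyset$.
\item Let $K\subset\RR^4$ be compact, and let $g=g'$ on an open set $\mathcal O\supset\Jc^+(K)\cap\Jc^-(K)$. Choose a smooth $\vartheta$ equal to $1$ near $\Jc^-(K)\setminus\mathcal O$ and to $0$ near $\Jc^+(K)\setminus\mathcal O$. Then, for $\supp F\subset K$,
\[
R_{g'}(F)=U^{-1}\star R_g(F)\star U,\qquad U=S_g^{-1}\star S_{g+\vartheta(g'-g)} .
\]
\end{enumerate}
\end{lemma}

By (i), $R_\chi(F)$ makes sense for every smooth real $\chi$ that vanishes for $t\ll0$.

\subsection{The boundary correction to the BV operator}

Put
\[
\Omega_g(F',F)\doteq R_g(F')\star R_g(F)-R_g(F'\otimes F).
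\]
By Lemma \ref{lem:causal}(ii),
\begin{equation}\label{e:Omega}
\Omega_g(F',F)=
\begin{cases}
0&\text{if }\supp F'\cap\Jc^-(\supp F)=\emptyset,\\
[R_g(F'),R_g(F)]_\star&\text{if }\supp F'\cap\Jc^+(\supp F)=\emptyset.
\end{cases}
\end{equation}
The next identity, and its combination with \eqref{e:Omega}, are from \cite[Sections 4.2 and 5.1]{RS}. We repeat the short derivation to fix conventions.

\begin{proposition}\label{prop:RS}
Let $g=1$ near $\supp F$. Then $\hat sF\doteq\langle\QME'(V[g]),F\rangle$ is independent of $g$ and supported in $\supp F$. It satisfies $\hat s^2F=0$ and
\begin{equation}\label{e:RS}
R_g(\hat sF)=Q_0R_g(F)-i\,\Omega_g(J[g],F).
\end{equation}
\end{proposition}
\begin{proof}
The first claim is the locality of $\QME$. Differentiate the consistency condition at $V=V[g]$ in the direction $F$. This equates $\hat s^2F$, up to sign, with $\QME''(V)$ evaluated on $F$ and $J=J[g]$. That term vanishes because the supports are disjoint.

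Differentiating the first identity in (T5) gives
\[
Q_0T(F\otimes e^{iV})=T(\hat sF\otimes e^{iV})-iT(J\otimes F\otimes e^{iV}).
\]
Together with $Q_0S_g^{-1}=iR_g(J)\star S_g^{-1}$ this yields \eqref{e:RS}. Odd $F$ are treated with an auxiliary odd parameter.
\end{proof}

From now on, antifields are set to zero after $R_g$ or $S$ has been applied. Then $Q_0$ in \eqref{e:RS} may be replaced by $s_0$, modulo $\I$.

\begin{definition}
An \emph{observable field} is a density $O$ of ghost number zero, with constant coefficients, such that $\hat s\,O(f)=0$ for all $f\in C_c^\infty(\RR^4)$.
\end{definition}

This class is stable under the involution and under Lorentz transformations. Every gauge-invariant polynomial in the curvature and its covariant derivatives becomes an observable field after the addition of quantum corrections \cite{Hol08,Fro}.

\section{The smoothened boundary in the adiabatic limit}

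\subsection{Smoothened Cauchy surfaces}

Fix a smooth real function $\chi(t)$, equal to $0$ for $t\leq-2$ and to $1$ for $t\geq-1$. For any cutoff $g$ write $g_N=g(2^{-N}\cdot)$, and put $R_N=R_{\chi_N}$. The $N$th smoothened Cauchy surface is the slab containing $\supp d\chi_N$.

\begin{definition}[Boundary derivations]
Let $\chi'$ be a smooth real function of $t$ vanishing for $t\ll0$. Let $k$ be a real density whose coefficients are compactly supported functions of $t$. Choose a real $\zeta\in C_c^\infty(\RR^3)$ with integral $1$, and set
\[
\Bd_{\chi'}(k)\doteq-i\ad_K,\qquad K=R_{\chi'}\Big(\int\zeta k\Big).
\]
\end{definition}

For $X\in\W_c$ we have
\begin{equation}\label{e:inner}
\Bd_{\chi'}(k)X=-i\Big[R_{\chi'}\Big(\int\xi k\Big),X\Big]_\star
\end{equation}
whenever $\xi\in C_c^\infty(\RR^3)$ equals $1$ on a large enough ball. Indeed, by Lemma \ref{lem:causal}(i), distant parts of $k$ give functionals that are spacelike to $X$. In particular $\Bd_{\chi'}(k)$ does not depend on $\zeta$.

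We apply this to two densities. The boundary current gives the odd derivations
\[
s_{[N]}\doteq s_0+\Bd_{\chi_N}(j[\chi_N]).
\]
To move the boundary, put $\chi^u=\chi_N+u(\chi_{N+1}-\chi_N)$, and let $\gamma_N$ be the value at $u=1$ of the solution of
\[
\partial_u\gamma(u)=\Bd_{\chi^u}(\partial_uv[\chi^u])\circ\gamma(u),\qquad\gamma(0)=\mathrm{id}.
\]
The generator is $O(\lambda)$ and is polynomial in $u$ at each order. Hence $\gamma_N=\mathrm{id}+O(\lambda)$ is an automorphism of $\W[[\lambda]]$ with tame coefficients, preserving $\I$ and ghost number. Since $K$ is hermitian in both cases, $\gamma_N$ commutes with the involution and $s_{[N]}$ has the same reality property as $s_0$.

\begin{proposition}\label{prop:boundary}
If $\supp F\subset\{t>-2^N\}$, then
\[
\gamma_NR_N(F)=R_{N+1}(F),\qquad s_{[N]}R_N(F)\approx R_N(\hat sF).
\]
At each order in $\lambda$, the maps
\[
\tilde\gamma_N^{\pm1}\doteq\delta^N\gamma_N^{\pm1}\delta^{-N},\qquad\tilde s_N\doteq2^N\delta^Ns_{[N]}\delta^{-N}
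\]
are polynomials in $N$ with tame coefficients.
\end{proposition}
\begin{proof}
Choose $\xi$ equal to $1$ on a large ball. Then choose $g=\kappa\chi_N$, with $\kappa\in C_c^\infty(\RR^4)$ equal to $1$ on a much larger ball. The support of $J[g]-\int\xi j[\chi_N]$ misses $\Jc^-(\supp F)$, and the support of $\int\xi j[\chi_N]$ misses $\Jc^+(\supp F)$. Equations \eqref{e:Omega}, \eqref{e:RS} and \eqref{e:inner} now give the second identity.

For $g=\kappa\chi^u$, the definition of $R_g$ gives $\partial_uR_g(F)=-i\Omega_g(\partial_uV[g],F)$. The same splitting turns this into
\[
\partial_uR_{\chi^u}(F)=\Bd_{\chi^u}(\partial_uv[\chi^u])R_{\chi^u}(F),
\]
which proves the first identity.

For the last claim, note that $\delta^N\ad_K\delta^{-N}=2^{3N}\ad_{\delta^NK}$, and use the function $2^{-3N}\zeta(2^{-N}\cdot)$ in place of $\zeta$. As $v$ has dimension $4$ and $j$ has dimension $5$,
\[
V[g_N]=\delta^{-N}V[g],\qquad\int\zeta(2^{-N}\cdot)\,j[\chi_N]=2^{-N}\delta^{-N}\int\zeta j[\chi].
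\]
The corresponding identity for $\partial_uv[\chi^u]$ has no factor $2^{-N}$. The claim follows from (T4), Lemma \ref{lem:ad} and $\delta s_0\delta^{-1}=\frac12s_0$.
\end{proof}

\subsection{Interacting fields and the BRST differential}

\begin{definition}
Put $\beta_N=\gamma_{N-1}\cdots\gamma_0$ and $s=s_{[0]}$. The \emph{interacting field} of a local functional $F$ is
\[
\Phi(F)\doteq\beta_N^{-1}R_N(F),
\]
for any $N$ with $\supp F\subset\{t>-2^N\}$.
\end{definition}

This is independent of $N$ by Proposition \ref{prop:boundary}.

\begin{proposition}\label{prop:s}
On $\W[[\lambda]]$ we have $s^2\approx0$ and $\beta_Ns\approx s_{[N]}\beta_N$. Consequently $s\Phi(F)\approx\Phi(\hat sF)$ for all $F$.
\end{proposition}
\begin{proof}
Let $L$ be either $s^2$ or $\beta_N^{-1}s_{[N]}\beta_N-s$. Then $L=\sum\lambda^nL_n$, where the $L_n$ are tame graded derivations preserving $\I$. By Propositions \ref{prop:RS} and \ref{prop:boundary}, $LR_0(\varphi(f))\approx0$ whenever $\supp f\subset\{t>-1\}$.

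Suppose that $L_j\W\subset\I$ for $j<n$. Since $R_0(\varphi(f))=\varphi(f)+O(\lambda)$, we get $L_n\varphi(f)\approx0$ for these $f$. The free equations are hyperbolic, so every $\varphi(f)$ with $f\in C_c^\infty$ agrees modulo $\I$ with a linear functional supported in $\{t>-1\}$. The $\varphi(f)$ generate a dense subalgebra and $\I$ is closed. Hence $L_n\W\subset\I$, and induction concludes.
\end{proof}

Call a sequence in $\Sch$, or in a fixed $\W_r$, \emph{moderate} if each seminorm grows at most like a power of $2^N$. Call it \emph{negligible} if each seminorm decays faster than every power of $2^{-N}$. A sequence of linear maps is moderate if it obeys continuity estimates whose indices are independent of $N$ and whose constants grow at most like a power of $2^N$. Such maps preserve both classes.

The maps $\delta^{\pm N}$ are moderate. So are the $\beta_N^{\pm1}$, because at order $\lambda^n$ at most $n$ of the factors $\gamma_j^{\pm1}=\delta^{-j}\tilde\gamma_j^{\pm1}\delta^j$ contribute a term other than the identity. By (T2) and Lemma \ref{lem:contraction}, the maps $f\mapsto R_{g_N}(O(f))$ are moderate on $\Sch(\RR^4)$ for each $g\in C_c^\infty$.

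\begin{lemma}\label{lem:tempered}
Each coefficient of $f\mapsto\Phi(O(f))$ extends to a continuous map from $\Sch(\RR^4)$ to some $\W_r$.
\end{lemma}
\begin{proof}
Let $g\in C_c^\infty$ agree with $\chi$ near the causal past of the closed unit ball. Decompose $f=\sum_Nf^N$ dyadically, with $f^N$ supported in $|x|<2^N$. The sequence $f^N$ is negligible, with bounds given by Schwartz seminorms of $f$. Hence $\sum_N\Phi(O(f^N))=\sum_N\beta_N^{-1}R_{g_N}(O(f^N))$ converges and is continuous in $f$.
\end{proof}

Given densities $O_1,\dots,O_\ell$, the kernel theorem extends the product
\[
\Phi(O_1(f_1))\star\dots\star\Phi(O_\ell(f_\ell))
\]
to all $h\in\Sch(\RR^{4\ell})$. We denote the result by $\Phi[h]$, leaving the densities implicit, and define $R_g[h]$ likewise.

\subsection{Sending the boundary to past infinity}

\begin{theorem}\label{thm:limit}
The limit $\omega(X)\doteq\lim_N\omega_0(\beta_NX)$ exists for all $X\in\W[[\lambda]]$. It is a normalised hermitian functional of ghost number zero, vanishes on $\I$, and equals $\omega_0$ at $\lambda=0$. For each $r$ there are $r',k$, and for each $m$ there is $m'$, such that for $X\in\W_r$ and $N\geq1$
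\begin{align}
|\delta^N\beta_NX-\omega(X)1|_{r',m}&\lesssim N^k2^{-N}|X|_{r,m'},\label{e:rate}\\
|\omega(\beta_N^{-1}\delta^{-N}X)|&\lesssim N^k|X|_{r,m'}.\label{e:shifted}
\end{align}
\end{theorem}
\begin{proof}
Fix $N_0\geq0$, and for $N\geq N_0$ write
\[
\delta^N\beta_N\beta_{N_0}^{-1}\delta^{-N_0}X=a_N1+Y_N,\qquad\omega_0(Y_N)=0 .
\]
The step from $N$ to $N+1$ is the map $\delta\tilde\gamma_N$, which fixes $1$. With $\pi Y=Y-\omega_0(Y)1$ we obtain
\[
Y_{N+1}=\delta Y_N+\delta\pi(\tilde\gamma_N-\mathrm{id})Y_N,\qquad a_{N+1}-a_N=\omega_0(\tilde\gamma_NY_N).
\]
We claim that the coefficient $Y_{N,n}$ of $\lambda^n$ lies in a space $\W_{r_n}$ independent of $N$, and that
\begin{equation}\label{e:induction}
|Y_{N,n}|_{r_n,m}\lesssim(1+N)^{k_n}2^{N_0-N}|X|_{r,m'}
\end{equation}
uniformly in $N_0$. For $n=0$ this is \eqref{e:contract}.

For $n>0$, the second term of the recursion involves only lower orders, since $\tilde\gamma_N-\mathrm{id}=O(\lambda)$. By Proposition \ref{prop:boundary}, the induction hypothesis and \eqref{e:contract}, the numbers $y_N=|Y_{N,n}|_{r_n,m}$ satisfy
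\[
y_{N+1}\leq\tfrac12y_N+C(1+N)^k2^{N_0-N}|X|_{r,m'},\qquad y_{N_0}=0,
\]
for suitable $r_n,k,m'$ and $C$. Multiplying by $2^{N+1}$ and summing gives \eqref{e:induction} with $k_n=k+1$.

The increments $a_{N+1}-a_N$ obey a bound of the same form, so $a_N$ converges. Taking $N_0=0$ gives the existence of $\omega$ and \eqref{e:rate}. Summing the increments from a general $N_0$ gives \eqref{e:shifted}. The remaining properties hold for each $\omega_0\circ\beta_N$.
\end{proof}

\begin{theorem}[Decoupling of the boundary current]\label{thm:ward}
For all $X\in\W[[\lambda]]$ we have $\omega_0(\beta_NsX)=O(N^k4^{-N})$. In particular $\omega\circ s=0$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:s}, and since derivations annihilate $1$,
\[
\omega_0(\beta_NsX)=\omega_0(s_{[N]}\beta_NX)=2^{-N}\omega_0\big(\tilde s_N(\delta^N\beta_NX-\omega(X)1)\big).
\]
Now apply Proposition \ref{prop:boundary} and \eqref{e:rate}.
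\end{proof}

Since $\omega_0\circ s_0=0$, the quantity just estimated is exactly the contribution of the current on the $N$th boundary. We show next that the shape of the boundary is immaterial.

\begin{proposition}\label{prop:shape}
Let $g\in C_c^\infty(\RR^4,\RR)$ equal $1$ near the origin, and let $h\in\Sch(\RR^{4\ell})$. For some $r,k$ and all $m$,
\[
\big|\delta^NR_{g_N}[h]-\omega(\Phi[h])1\big|_{r,m}=O(N^k2^{-N}).
\]
The bound is uniform for $h$ in a bounded set, and for $g$ in a bounded set of functions equal to $1$ on a fixed ball.
\end{proposition}
\begin{proof}
Let $K$ be a closed ball about the origin, so small that $g=\chi=1$ near $\Jc^+(K)\cap\Jc^-(K)$. Multiply $h$ by a rescaled cutoff to obtain $h^N$, supported in $(2^NK)^\ell$. The sequence $h^N$ is bounded and $h-h^N$ is negligible, so we may replace $h$ by $h^N$. By Lemma \ref{lem:causal},
\[
R_{g_N}[h^N]=U_N^{-1}\star\beta_N\Phi[h^N]\star U_N,
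\]
where $U_N$ is built from the $S$-matrices of fixed cutoffs rescaled by $2^N$. By (T4), $\delta^NU_N^{\pm1}$ is polynomial in $N$, with coefficients in $\W$ that are bounded when $g$ is. Conjugation fixes $1$, so the claim follows from \eqref{e:rate} and the first two estimates of Lemma \ref{lem:contraction}.
\end{proof}

\begin{proposition}\label{prop:spectrum}
Suppose that $\hat h(p)=\int he^{i\sum p_jx_j}dx$ has compact support in $\{\sum_jp_j\notin\Vp\}$. Then $\omega(Y\star\Phi[h])=0$ for all $Y\in\W[[\lambda]]$.
\end{proposition}
\begin{proof}
Take $g$ as in the proof of Lemma \ref{lem:tempered}. The moderate maps $h\mapsto\beta_N\Phi[h]$ and $h\mapsto R_{g_N}[h]$ agree on functions supported in $|x|<2^N$. Their difference on a fixed $h$ is therefore negligible. As $\beta_NY$ is moderate,
\[
\omega(Y\star\Phi[h])=\lim_N\omega_0(\beta_NY\star R_{g_N}[h]).
\]
Each coefficient of $R_{g_N}[h]$ is a finite sum of terms $\Theta(h\otimes G(2^{-N}\cdot))$. Here $G$ is a tensor product of copies of $g$ and $g^2$, and $\Theta\colon\Sch\to\W_r$ is continuous and commutes with translations.

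The Fourier transform of $G(2^{-N}\cdot)$ is negligible outside any neighbourhood of zero. Up to a negligible error, the total momentum of the argument of $\Theta$ thus lies in a compact set disjoint from $\Vp$. The same then holds for its image $Z$. The kernels of $Z$ vanish on $\Cone^n$, so $\omega_0(\beta_NY\star Z)=0$.
\end{proof}

\section{Physical states on Minkowski spacetime}

We compare the free and interacting state spaces through their null ideals,
\begin{align*}
\Nul_0&\doteq\{X\in\W\mid\omega_0(Y\star X)=0\text{ for all }Y\},\\
\Nul&\doteq\{X\in\W[[\lambda]]\mid\omega(Y\star X)=0\text{ for all }Y\}.
\end{align*}
Both are closed left ideals, contain $\I$, and are graded by ghost number. If $\lambda X\in\Nul$ then $X\in\Nul$, and if $X\in\Nul$ then $X|_{\lambda=0}\in\Nul_0$. Theorem \ref{thm:ward} gives
\begin{equation}\label{e:skew}
\omega((sX)^*\star Y)=-\omega(X^*\star sY),
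\end{equation}
so that $s\Nul\subset\Nul$.

\subsection{The free state space}

Let $\Gamma=\{p^0\leq|\vec p|/2\}$, a closed cone meeting $\Vp$ only at the origin. Fix a function $\theta$, smooth and homogeneous of degree zero on $\RR^4\setminus\{0\}$, supported in $\Gamma$ and equal to $1$ for $p^0\leq|\vec p|/4$. Put $e=(1-\kappa)\theta$, with $\kappa\in C_c^\infty(\RR^4)$ equal to $1$ near the origin.

Modulo $\I$ we can eliminate $B$. A functional of $(A,c,\bar c)$ lies in $\Nul_0$ exactly when each $\hat X_n$ vanishes on $\Cone^n$. On the support of $\prod_j(1-e(p_j))$ we have $\jb{p}\lesssim\jb{\sum p_j}$, so
\begin{equation}\label{e:schwartz}
\hat X_n\prod_j(1-e(p_j))\in\Sch(\RR^{4n}).
\end{equation}
This function agrees with $\hat X_n$ on $\Cone^n$.

Let $\Dom$ be the nuclear Fr\'echet space of restrictions to $\Cone$ of functions in $\Sch(\RR^4)$. By \eqref{e:schwartz} and Corollary \ref{cor:several}, the $n$-particle part of $(\W/\Nul_0,s_0)$ is the graded symmetric part of $E^{\hot n}$. Here, up to nonzero constants, $E$ is the complex
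\[
\Dom\otimes\mathfrak g\xrightarrow{\ f\mapsto p_\mu f\ }\Dom^4\otimes\mathfrak g\xrightarrow{\ f_\mu\mapsto p^\mu f_\mu\ }\Dom\otimes\mathfrak g
\]
in ghost numbers $-1,0,1$.

\begin{proposition}[Kugo--Ojima mechanism]\label{prop:KO}
Let $X\in\W$ have ghost number zero and $s_0X\in\Nul_0$. Then $\omega_0(X^*\star X)\geq0$, and equality implies $X\in s_0\W+\Nul_0$.
\end{proposition}
\begin{proof}
The first map of $E$ is injective. By Lemma \ref{lem:division}(ii), its range is the joint kernel of the functionals
\[
\mathrm{ev}_{p,\varepsilon}(f)=\varepsilon^\mu f_\mu(p),\qquad p\in\Cone\setminus\{0\},\quad\varepsilon\in p^\perp\otimes\mathfrak g^* .
\]
By Lemma \ref{lem:division}(iii), the second map has range $\{f\mid f(0)=0\}$. Both ranges are closed, so the K\"unneth formula applies. As $H^{-1}(E)=0$, it gives $H^0(E^{\hot n})=H^0(E)^{\hot n}$.

Hence, up to an exact term, the $n$-particle wave function of $X$ is a function $\psi_n$ with vector components only, transverse in each variable. The exact term does not affect $\omega_0(X^*\star X)$. Minus the Minkowski metric is positive semidefinite on $p^\perp$, with radical spanned by $p$. Therefore $\omega_0(X^*\star X)\geq0$.

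In the case of equality, $\psi_n$ is annihilated by all tensor products of the $\mathrm{ev}_{p,\varepsilon}$. These functionals separate the points of $H^0(E)$, so their tensor products separate the points of $H^0(E)^{\hot n}$. Thus $\psi_n$ is exact. Symmetrising a primitive concludes the proof.
\end{proof}

\subsection{The interacting state space}

The next result says that $\W[[\lambda]]/\Nul$ reduces to $\W/\Nul_0$ modulo $\lambda$. Having no $\lambda$-torsion, it is a flat deformation of the free state space.

\begin{proposition}[Flatness]\label{prop:flat}
Every $X\in\Nul_0$ is the value at $\lambda=0$ of an element of $\Nul$.
\end{proposition}
\begin{proof}
We may assume that $X$ is independent of $B$ and homogeneous of degree $n\geq1$, with kernel vanishing on $\Cone^n$. Write
\[
\hat X_n=\hat X_n\prod_j(1-e(p_j))+\sum_j\hat X_n\,e(p_j)\prod_{i<j}(1-e(p_i)).
\]
By \eqref{e:schwartz} and Corollary \ref{cor:several}, the first term is a sum of multiples of the $p_j^2$, which lie in $\I$, and of Schwartz functions supported where some $p_j\in\Gamma$. After relabelling, it suffices to lift a functional whose unsymmetrised kernel $Z$ has all $\|Z\|_{r,m}$ finite and is supported in $\{p_n\in\Gamma\}$.

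\emph{Product kernels.} Suppose first that $Z=\sum_a\hat Y_a\otimes\hat f_a$ is a finite sum of products of Schwartz functions, with $\supp\hat f_a\subset\Gamma$. Put
\[
\Lambda(Z)\doteq\sum_aY_a\star\Phi(\varphi(f_a)).
\]
Each $\hat f_a$ vanishes to infinite order at the origin. It is therefore a limit in $\Sch$ of functions with compact support disjoint from $\Vp$. By Proposition \ref{prop:spectrum} and Lemma \ref{lem:tempered}, $\Phi(\varphi(f_a))\in\Nul$, and so $\Lambda(Z)\in\Nul$. Since $\hat f_a$ vanishes on $\Cone$, the product $Y_a\star\varphi(f_a)$ has no contraction term. Thus $\Lambda(Z)|_{\lambda=0}$ is the functional with kernel $Z$.

\emph{General kernels.} Any $Z$ is a limit of such sums in the seminorms $\|\cdot\|_{r+1,m}$, and $\Nul$ is closed. It remains to show that for each $r$ there is $r'$, and for each $m$ there is $m'$, with
\begin{equation}\label{e:Lambda}
\|\Lambda(Z)\|_{r',m}\lesssim\|Z\|_{r,m'} .
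\end{equation}
Adjoin an external field $\sigma$, with zero two-point function, as a source for $\varphi$. The proof of Lemma \ref{lem:tempered} applies to the density $\sigma\varphi$, with $\sigma$ counted among the arguments of the kernels. At a given order it yields an index $r_1$ such that each $\|\Phi((\sigma\varphi)(f))\|_{r_1,m_1}$ is bounded by a single Schwartz norm of $f$. Hence, for any $m_1$ and all large $k$, the functional
\[
\Psi_k\doteq\Phi\big((\sigma\varphi)(\jb{x}^{-2k})\big)
\]
is defined by continuity and has $\|\Psi_k\|_{r_1,m_1}<\infty$. It is linear in $\sigma$, and its value at $\sigma=\jb{x}^{2k}f$ is $\Phi(\varphi(f))$.

It follows that $\Lambda(Z)$ is a finite sum of contractions of $\jb{x_n}^{2k}Z$ with the kernels of $\Psi_k$. The factor $\jb{x_n}^{2k}$ is a differential operator in $p_n$, so it preserves the support condition. The momentum $l_0=-p_n$ of $\sigma$ is therefore integrated over $-\Gamma$ with Lebesgue measure. The momenta $l_1,\dots,l_q$ coming from the star product are integrated over $\Cone$.

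The closed cones $\Gamma$ and $\Vp$ meet only at the origin, so
\[
|l_0|+|l_1|+\dots+|l_q|\lesssim|l_0+l_1+\dots+l_q|
\]
on the domain of integration. Lemma \ref{lem:contraction} applies, with $r'$ and $M$ independent of $m$ and $k$. Given $m$, choose $k$ for $m_1=m+M$. This proves \eqref{e:Lambda}.
\end{proof}

We can now run the deformation argument of \cite[Theorem 4]{DF}.

\begin{theorem}[Positivity]\label{thm:positivity}
Let $X\in\W[[\lambda]]$ have ghost number zero and $sX\in\Nul$. Then $\omega(X^*\star X)\geq0$.
\end{theorem}
\begin{proof}
The series is real. Put $X^0=X|_{\lambda=0}$, so that $s_0X^0\in\Nul_0$. If $\omega_0((X^0)^*\star X^0)>0$ we are done. Otherwise Proposition \ref{prop:KO} gives $Y$, of ghost number $-1$, with $X^0-s_0Y\in\Nul_0$. By Proposition \ref{prop:flat},
\[
X=sY+Z+\lambda X',\qquad Z\in\Nul,
\]
where we may take $Z$ and $X'$ of ghost number zero. Then $\lambda\,sX'=sX-s^2Y-sZ\in\Nul$, and hence $sX'\in\Nul$. By \eqref{e:skew}, $sY$ is orthogonal to itself and to $X'$. Thus
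\[
\omega(X^*\star X)=\lambda^2\,\omega((X')^*\star X'),
\]
and $X'$ satisfies the hypotheses again. If the iteration stops after $k$ steps, the series is $\lambda^{2k}(b_0+O(\lambda))$ with $b_0>0$. If it never stops, the series is zero.
\end{proof}

\subsection{The Wightman axioms}

For a test function $h$ attached to $(O_1,\dots,O_\ell)$, let $h^*(x_1,\dots,x_\ell)=\overline{h(x_\ell,\dots,x_1)}$, attached to $(O_\ell^*,\dots,O_1^*)$.

\begin{theorem}\label{thm:wightman}
Consider Yang--Mills theory with compact semisimple gauge group, renormalised as in Theorem \ref{thm:hollands}. Let $g\in C_c^\infty(\RR^4,\RR)$ equal $1$ near the origin. For observable fields $O_1,\dots,O_\ell$ and $h\in\Sch(\RR^{4\ell})$, the limit
\[
W(h)\doteq\lim_{\rho\to\infty}\omega_0\big(R_{g(\cdot/\rho)}[h]\big)\in\CC[[\lambda]]
\]
exists and is independent of $g$. It has the following properties.
\begin{enumerate}[label=\textup{(W\arabic*)}]
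\item Its coefficients are tempered distributions, $W(1)=1$ and $W(h^*)=\overline{W(h)}$.
\item It is covariant under the proper orthochronous Poincar\'e group.
\item As a distribution in $\hat h$, it is supported where $p_j+\dots+p_\ell\in\Vp$ for all $j$.
\item It is symmetric under the exchange of adjacent fields at spacelike separation.
\item $\sum_{a,b}W(h_a^*\otimes h_b)\geq0$ for every finite family $h_a\in\Sch(\RR^{4\ell_a})[[\lambda]]$.
\item For spacelike $a$ and $\rho\to\infty$, at each order in $\lambda$,
\[
W(h\otimes\tau_{\rho a}h')=W(h)W(h')+O(\rho^{-1}\log^k\rho).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $N$ with $2^N\leq\rho<2^{N+1}$, and apply Proposition \ref{prop:shape} to the bounded family $g(2^N\cdot/\rho)$. This gives $W(h)=\omega(\Phi[h])$. Property (W1) follows from Lemma \ref{lem:tempered} and Theorem \ref{thm:limit}.

By (T3), a Poincar\'e transformation $x\mapsto Lx+a$ of the fields can be moved onto the cutoff, where it replaces $g$ by $g(L\cdot+a/\rho)$. Proposition \ref{prop:shape} covers this family too, which proves (W2). Property (W3) is Proposition \ref{prop:spectrum}, and (W4) follows from Lemma \ref{lem:causal}(ii).

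For (W5), Proposition \ref{prop:s} gives $s\Phi(O(f))\approx0$ for every observable field. Since $s$ is a continuous derivation, $X=\sum_a\Phi[h_a]$ satisfies $sX\approx0$. Theorem \ref{thm:positivity} applies.

For (W6), choose $N$ so that $b=2^{-N}\rho a$ has $\frac14\leq|b|\leq\frac12$. Then $b$ ranges over a compact set of spacelike vectors, and the estimates below are uniform on it. Take $g$ with support so small that $\supp g$ and $b+\supp g$ are spacelike separated. Let $K$ be a much smaller ball about the origin. Up to negligible errors, we may assume that $h$ and $h'$ are supported in $2^NK$ in each variable.

Apply Lemma \ref{lem:causal} to the set $K\cup(b+K)$ and the cutoffs $\chi$ and $g+\tau_bg$, all rescaled by $2^N$. Each bump misses the causal past of the other, so
\[
\delta^N\beta_N\Phi[h\otimes\tau_{\rho a}h']=U_N^{-1}\star X_N\star\tau_bX'_N\star U_N,
\]
where $X_N=\delta^NR_{g_N}[h]$, $X_N'=\delta^NR_{g_N}[h']$, and the seminorms of $U_N^{\pm1}$ grow polynomially in $N$. By Proposition \ref{prop:shape}, $X_N-W(h)1$ and $X'_N-W(h')1$ are $O(N^k2^{-N})$ in the seminorms $|\cdot|_{r,m}$.

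Both functionals are supported in $\supp g$, and $\Delta^+$ is smooth between $\supp g$ and $b+\supp g$. The product $X_N\star\tau_bX'_N$ is therefore continuous for these seminorms in both factors. Hence the right-hand side above equals $W(h)W(h')1+O(N^k2^{-N})$, with a larger $k$. Applying $\omega\circ\beta_N^{-1}\delta^{-N}$ and using \eqref{e:shifted} proves (W6).
\end{proof}

\begin{corollary}
The observable fields act as local, covariant operator-valued distributions on a pre-Hilbert space over $\CC[[\lambda]]$. This space carries a unitary representation of the Poincar\'e group satisfying the spectrum condition \textup{(W3)}. It has a cyclic invariant unit vector, whose multiples are the only translation-invariant vectors.
\end{corollary}
\begin{proof}
By (W5), the Cauchy--Schwarz inequality holds in the ordered ring $\RR[[\lambda]]$. The algebraic part of Wightman's reconstruction then applies as in \cite{BW}. Let $\Omega$ be the cyclic vector. If $\psi$ is translation invariant, (W6) shows that $\psi-\langle\Omega,\psi\rangle\Omega$ is orthogonal to every vector, so it vanishes.
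\end{proof}

\begin{remark}
Property (W5) constrains the radiative corrections. Suppose that an observable field vanishes on shell at $\lambda=0$, as the divergence of a higher-spin current does. Then the first nonzero coefficient of its two-point function, if there is one, occurs at even order and has a positive measure as its Fourier transform.
\end{remark}

\subsection{Comparison to earlier constructions}

The existence of $W$ and properties (W1)--(W4) are due to Duch \cite{Duc17,Duc18}, for a larger class of models; see also \cite{Ste} for a different construction of perturbative Wightman functions. We gave an independent proof because we need $\omega$ on all of $\W[[\lambda]]$, with the bounds of Theorem \ref{thm:limit}. The elements $Y$, $Z$ and $X'$ in the proof of Theorem \ref{thm:positivity} need not be products of interacting fields. Positivity of the limit is also addressed in \cite{Duc17}, but an argument based on the scalar product of the free Fock space is not available when that product is indefinite. Theorems \ref{thm:ward} and \ref{thm:positivity}, Proposition \ref{prop:flat}, and hence (W5), together with (W6), are what we add.

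In \cite{DF,Hol08} the interacting BRST charge is a power series of operators on the free state space, and this is where the compactness of space enters. On a noncompact smoothened Cauchy surface we only use the derivation that the current defines. An operator reappears in the limit: by \eqref{e:skew} and Proposition \ref{prop:s}, $-is$ induces a hermitian charge on $\W[[\lambda]]/\Nul$, which squares to zero and annihilates the vacuum. The existence of such a charge is a basic postulate of the operator formalism of Kugo and Ojima \cite{KO}.

\appendix
\section{More on functions on the light cone}

Call a function \emph{flat} if it vanishes to infinite order at the origin. A flat Schwartz function remains one after multiplication by a homogeneous function that is smooth away from the origin.

\begin{lemma}\label{lem:division}
Let $f,f_\mu\in\Sch(\RR^4)$.
\begin{enumerate}[label=\textup{(\roman*)}]
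\item If $f=0$ on $\Cone$, then $f=p^2u+f'$ with $u,f'\in\Sch$ and $\supp f'\subset\Gamma$.
\item If $p_\mu f_\nu=p_\nu f_\mu$ on $\Cone$, then $f_\mu=p_\mu u$ on $\Cone$ for some $u\in\Sch$.
\item If $f(0)=0$, then $f=p^\mu u_\mu$ with $u_\mu\in\Sch$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Restricting to rays shows that each homogeneous Taylor component of $f$ at the origin vanishes on $\Cone$. It is thus divisible by $p^2$. By Borel's lemma we can subtract $p^2u_0$, with $u_0\in C_c^\infty$, and assume that $f$ is flat. Put $f'=\theta f$ and $u=(1-\theta)f/p^2$. On the support of $1-\theta$ the denominator vanishes only on $\Cone$. In a conic neighbourhood of $\Cone$,
\[
\frac{f(p)}{p^2}=\frac1{p^0+|\vec p|}\int_0^1(\partial_0f)\big(|\vec p|+z(p^0-|\vec p|),\vec p\,\big)\,dz .
\]
Hence $u$ is a flat Schwartz function.

(ii) The homogeneous Taylor components $P_\mu$ of $f_\mu$ satisfy $p_\mu P_\nu=p_\nu P_\mu$ in the integral domain $\CC[p]/(p^2)$. Its quotient by $p_1$ is again an integral domain, in which $p_2\neq0$. So $p_2P_1=p_1P_2$ implies $P_1=p_1P$ for some $P$. Then $p_1(P_\mu-p_\mu P)=0$, which gives $P_\mu=p_\mu P$ modulo $p^2$. By Borel's lemma we can subtract $p_\mu u_0$ and multiples of $p^2$, and assume that the $f_\mu$ are flat. Now take $u=(1-\theta)f_0/p_0$.

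(iii) Use Taylor's formula near the origin, and divide by $|p|^2$ away from it.
\end{proof}

We use two standard facts about nuclear Fr\'echet spaces \cite{Gro}. First, $\hot$ preserves short exact sequences. This implies the K\"unneth formula for bounded complexes whose differentials have closed range. Second, tensor products of separating families of continuous functionals separate the points of the completed tensor product.

\begin{corollary}\label{cor:several}
The space $\Dom^{\hot n}$ is the space of restrictions to $\Cone^n$ of functions in $\Sch(\RR^{4n})$. A Schwartz function vanishing on $\Cone^n$ has the form $\sum_j(p_j^2u_j+f'_j)$, with $u_j,f'_j\in\Sch(\RR^{4n})$ and $f'_j$ supported in $\{p_j\in\Gamma\}$.
\end{corollary}
\begin{proof}
The map $\Sch(\RR^{4n})=\Sch^{\hot n}\to\Dom^{\hot n}$ is onto, and evaluations at points of $\Cone^n$ separate its target. This proves the first claim.

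Let $I$ be the kernel of $\Sch\to\Dom$, and let $\Sch_\Gamma$ be the space of Schwartz functions supported in $\Gamma$. By exactness, the kernel of $\Sch^{\hot n}\to\Dom^{\hot n}$ is the sum of the subspaces in which one factor is replaced by $I$. By Lemma \ref{lem:division}(i), the map $\Sch\oplus\Sch_\Gamma\to I$, $(u,f')\mapsto p^2u+f'$, is onto. It remains so after tensoring with the other factors.
\end{proof}

\end{document}
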